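\documentclass[a4paper,11pt,oneside]{article}

\usepackage[margin=22mm,includefoot]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\diag}{\mathrm{diag}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{convention*}{Notational convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{excursion}{Excursion}

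\begin{document}

\title{Finite groups of large rank\\defined by linearly many relators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent By the Golod--Shafarevich theorem, a finite nilpotent group of rank $d$ needs more than $d^2/4$ defining relators. We show that neither this bound nor any other superlinear bound holds for finite groups in general: for every $d\geq 2$ we construct a finite group of rank $d$ that has a presentation with $d$ generators and at most $250d$ relators. This is best possible up to the constant. We also show that, for fixed $n\geq 5$ and odd $q$, the direct power $\SL_n(q)^N$ can be defined by $O(\log N\log\log N)$ relators.\medskip

\noindent\textbf{MSC2020 classes:} 20F05 (primary), 20D06, 19C20 (secondary)
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is concerned with finite groups that need many generators but few relators. We write $\rank(\Gamma)$ for the least number of elements that generate a group $\Gamma$, and $\rho(\Gamma)$ for the least number of relators in a presentation of $\Gamma$. A presentation of a finite group has at least as many relators as generators, so the function
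\[ \rho(d)=\min\{\,\rho(\Gamma)\mid \Gamma\text{ is finite and }\rank(\Gamma)=d\,\} \]
satisfies $\rho(d)\geq d$. A presentation in which the two numbers agree is called \emph{balanced}. Mennicke's groups~\cite{Mennicke} have balanced presentations and show that $\rho(3)=3$. Whether a finite group of rank greater than~3 can have a balanced presentation is an old open problem, see \cite[Problem~1]{HNO}. Cuno and Williams~\cite{CunoWilliams} ruled this out, together with rank~3, for the presentations associated with digraphs whose underlying graph has girth at least~4.

The main evidence that large rank forces many relators is the Golod--Shafarevich theorem~\cite{GolodShafarevich}, as sharpened by Gasch\"utz and Vinberg (see~\cite{Ershov}). If a finite nilpotent group of rank $d\geq 1$ has a presentation with $g$ generators and $r$ relators, then
\begin{equation}\label{eq:GS}
r-g>\frac{d^2}{4}-d,\qquad\text{and in particular}\qquad r>\frac{d^2}{4}.
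\end{equation}
This remains true for an arbitrary finite group if $d\geq 1$ is the rank of its abelianization. If it were true with $d$ the rank of the group itself, then the problem on balanced presentations would have a negative answer and $\rho(d)$ would grow quadratically. To our knowledge no finite group violating~\eqref{eq:GS} has been found before, and the best upper bounds for $\rho(d)$ have been quadratic.

The natural groups on which to test~\eqref{eq:GS} are the direct powers $G^N$ of a non-trivial finite perfect group $G$. Their abelianizations are trivial, while their ranks grow like $\log N$ \cite{Hall,Wiegold}. The closest earlier result on their presentations is due to Bridson. For finite groups it reads as follows.

\begin{theorem}[{\cite[Theorem~1.1\,(4)]{Bridson}}]\label{thm:bridson}
Let $G$ be a non-trivial finite group with $H_1(G,\Z)=H_2(G,\Z)=0$. Then there are constants $c_0,c_1>0$ such that $c_0\log N\leq\rho(G^N)\leq c_1(\log N)^3$ for all $N\geq 2$.
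\end{theorem}

The upper bound is cubic in the rank, and so it is compatible with~\eqref{eq:GS}. Our main theorem shows that suitable direct powers can be defined by a number of relators that is linear in the rank.

\begin{maintheorem}\label{thm:A}
For every $d\geq 2$ there is a finite perfect group of rank $d$ that has a presentation with $d$ generators and at most $250d$ relators. It can be taken to be a direct power of $\SL_n(3)$, where $n=4\cdot 16^{\mu}$ and $\mu$ is any integer with $2^\mu\geq 26d$.
\end{maintheorem}

This determines the order of growth of $\rho(d)$.

\begin{maincorollary}\label{cor:B}
We have $d\leq\rho(d)\leq 250d$ for all $d\geq 1$. For every $d\geq 1000$ there is a finite group of rank $d$ with a presentation that violates both inequalities in~\eqref{eq:GS}.
\end{maincorollary}

In Theorem~\ref{thm:A} the direct factor depends on $d$. Bridson \cite[\S3.3]{Bridson} singled out the problem of improving the upper bound in Theorem~\ref{thm:bridson} for a fixed finite group. For special linear groups we come within a factor $\log\log N$ of the lower bound.

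\begin{maintheorem}\label{thm:C}
Fix $n\geq 5$ and an odd prime power $q$. As $N\to\infty$, the group $\SL_n(q)^N$ has a presentation with $O(\log N)$ generators and $O(\log N\log\log N)$ relators.
\end{maintheorem}

Our presentations are not balanced, and we do not solve the problem on balanced presentations of rank~4. What Corollary~\ref{cor:B} shows is that it cannot be solved by extending~\eqref{eq:GS} to all finite groups. It also leads to the following wider question.

\begin{question}
Is there a constant $c$ such that finite groups of arbitrarily large rank have presentations in which the number of relators exceeds the number of generators by at most $c$?
\end{question}

\begin{convention*}
We put $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. An element of a group and its image in a quotient are denoted by the same symbol. Rings are associative and have an identity. Throughout, $\F$ is a finite field of odd order, $n\geq 5$, and $G=\SL_n(\F)$. For a finite elementary abelian $2$-group $U$ the group algebra $\F[U]$ is a direct product of $|U|$ copies of $\F$, so
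\[ G(U):=\SL_n(\F[U])\cong G^{|U|}, \]
and $G\leq G(U)$ corresponds to the diagonal. We write $e_{ij}(r)$ for the elementary matrix with entry $r$ in position $(i,j)$. If $u^2=1$, then $h_{ij}(u)$ is the diagonal matrix with $u$ in positions $i$ and $j$ and with $1$ in the other positions.
\end{convention*}

\section{Steinberg groups}\label{sec:steinberg}

Let $R$ be a ring and let $m\geq 4$. The \emph{Steinberg group} $\St_m(R)$ has generators $x_{ij}(r)$, where $r\in R$ and $i,j\in\{1,\ldots,m\}$ are distinct, and relations
\begin{align*}
x_{ij}(r)x_{ij}(s)&=x_{ij}(r+s),\\
[x_{ij}(r),x_{jk}(s)]&=x_{ik}(rs) &&(i\neq k),\\
[x_{ij}(r),x_{kl}(s)]&=1 &&(j\neq k,\ i\neq l).
\end{align*}
Sending $x_{ij}(r)$ to $e_{ij}(r)$ maps it onto the group $\mathrm{E}_m(R)$ generated by the elementary matrices.

\begin{prop}[\cite{SuslinTulenbaev}, {\cite[Chapter~III, \S\S5--6]{Weibel}}]\label{prop:K2}
If $R$ is a finite semisimple ring and $m\geq 4$, then $\St_m(R)\to\mathrm{E}_m(R)$ is an isomorphism.
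\end{prop}

Indeed, a finite ring has stable rank~1, so the kernel is $K_2(R)$ by the stability theorem of Suslin and Tulenbaev. The functor $K_2$ commutes with finite products, is Morita invariant, and vanishes on finite fields.

We will also use a standard observation. Given a homomorphism $\psi$ defined on $\St_m(R)$, let $J$ be the set of all $r\in R$ such that $\psi(x_{ij}(r))=1$ for all $i\neq j$. By the first two relations, $J$ is a two-sided ideal and contains every $r$ with $\psi(x_{12}(r))=1$. Moreover, $\psi$ factors through $\St_m(R/J')$ for every ideal $J'\subseteq J$.

The next lemma produces the Steinberg relations over a group ring from those over the coefficient ring, by conjugating with elements that behave like diagonal matrices.

\begin{lemma}\label{lem:diagonal}
Let $F$ be a group, let $m\geq 4$, and let $D\leq F^m$ be a subgroup whose projection to any four coordinates is onto. Suppose that we are given homomorphisms from $\St_m(R)$ and from $D$ to a group $\Gamma$, and write $\xi_{ij}(r)$ for the image of $x_{ij}(r)$. Further suppose that $\xi_{ij}(r)$ commutes with the image of $\delta\in D$ whenever $\delta_i=\delta_j$. Then there is a homomorphism $\psi\colon\St_m(R[F])\to\Gamma$ with
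\[ \psi\bigl(x_{ij}(r\,\delta_i^{-1}\delta_j)\bigr)=\xi_{ij}(r)^{\delta}\qquad(r\in R,\ \delta\in D). \]
\end{lemma}

\begin{proof}
For $f\in F$ choose $\delta\in D$ with $\delta_i^{-1}\delta_j=f$ and put $\xi_{ij}(r,f)=\xi_{ij}(r)^\delta$. If $\delta'$ is another choice, then the $i$th and $j$th coordinates of $\delta'\delta^{-1}$ agree. So $\xi_{ij}(r,f)$ is well defined, and it is additive in $r$.

If $\{i,j\}\neq\{k,l\}$, then the values of $\delta_i^{-1}\delta_j$ and $\delta_k^{-1}\delta_l$ can be prescribed independently. Conjugating the relations of $\St_m(R)$ by suitable elements $\delta$ therefore gives
\begin{align*}
[\xi_{ij}(r,f),\xi_{jk}(s,f')]&=\xi_{ik}(rs,ff') &&(i\neq k),\\
[\xi_{ij}(r,f),\xi_{kl}(s,f')]&=1 &&(j\neq k,\ i\neq l,\ (i,j)\neq(k,l)).
\end{align*}
The second equation also holds for $(i,j)=(k,l)$. To see this, take a third index $p$ and write $\xi_{ij}(s,f')=[\xi_{ip}(s,f'),\xi_{pj}(1,1)]$; both entries of this commutator commute with $\xi_{ij}(r,f)$.

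We now send $x_{ij}(\sum_f r_ff)$ to $\prod_f\xi_{ij}(r_f,f)$. The first and third Steinberg relations are clearly respected. So is the second, because each $\xi_{ik}(\cdot,\cdot)$ commutes with each $\xi_{ij}(\cdot,\cdot)$ and each $\xi_{jk}(\cdot,\cdot)$, which makes the commutator multiplicative in both entries.
\end{proof}

Since $n\geq 5$, any four distinct indices can be carried to any other four by a signed permutation matrix in $G$, the sign being placed on a fifth index. We refer to conjugation by such a matrix as \emph{relabelling}. Both of our theorems rest on the following description of $G(U\times V)$ in terms of its subgroups $G(U)$ and $G(V)$.

\begin{lemma}\label{lem:gluing}
Let $U$ and $V$ be finite elementary abelian $2$-groups. The natural map
\[ G(U)\ast_G G(V)\longrightarrow G(U\times V) \]
is onto, and its kernel is the normal closure of the elements $[e_{12}(v),h_{12}(u)h_{34}(u)]$, where $u$ and $v$ run through generating sets of $U$ and $V$, respectively.
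\end{lemma}

\begin{proof}
These elements lie in the kernel. Let $\Gamma$ be the quotient of the amalgam by their normal closure. Let $D\leq G(U)$ be the group of diagonal matrices of determinant~1 with diagonal entries in $U$, regarded as a subgroup of $U^n$, and put $D_{ij}=\{\delta\in D\mid\delta_i=\delta_j\}$.

The group $D_{ij}$ is generated by the matrices $h_{ij}(u)h_{kl}(u)$, where $i,j,k,l$ are distinct and $u$ is one of the given generators. Indeed, if $p$ is a fifth index, then the product of $h_{ij}(u)h_{kp}(u)$ and $h_{ij}(u)h_{lp}(u)$ is $h_{kl}(u)$, and we then also obtain $h_{ij}(u)$.

Let $S$ be the set of all $r\in\F[V]$ such that, in $\Gamma$, the element $e_{ij}(r)$ centralizes $D_{ij}$ for all $i\neq j$. This is an additive subgroup. It contains $\F$, by a calculation in $G(U)$, and it contains the given generators of $V$, by relabelling. If $r,s\in S$, then $h_{ij}(u)h_{kl}(u)\in D_{ik}\cap D_{kj}$ commutes with $[e_{ik}(r),e_{kj}(s)]=e_{ij}(rs)$, so $rs\in S$. Hence $S=\F[V]$.

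We may therefore apply Lemma~\ref{lem:diagonal} with $m=n$, $R=\F[V]$, and $F=U$. By Proposition~\ref{prop:K2} we obtain a homomorphism $\psi\colon G(U\times V)\to\Gamma$. Its image contains $e_{ij}(r)$ for $r\in\F[V]$ and $e_{ij}(\lambda u)$ for $\lambda\in\F$, $u\in U$, so $\psi$ is onto. The composite of $\psi$ with the natural map $\Gamma\to G(U\times V)$ fixes every elementary matrix and is thus the identity. So both maps are isomorphisms.
\end{proof}

\section{Proving Theorem~\ref{thm:A}}\label{sec:A}

\subsection{Strategy}

In this section $\F=\F_3$, $\mu\geq 2$, $b=16^\mu$, and $n=4b$. We divide $\{1,\ldots,n\}$ into four consecutive blocks $I_1,I_2,I_3,I_4$ of size $b$. For a $b\times b$ matrix $M$ we write $E_{ij}(M)$ for the block elementary matrix with $M$ in block $(i,j)$. We fix an elementary abelian $2$-group $V$ of rank $b^2$.

We build up the groups $G(V),G(V^2),G(V^3),\ldots$ in turn. Each step multiplies the number of direct factors by $2^{b^2}>|G|^{1/26}$, so that $26d$ steps are enough to reach rank $d$. We shall show that each step costs one generator and at most eight relators.

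Six of these relators present $G(V)$ over $G$; they are found in Section~\ref{subsec:one}. The other two replace all the commutators of Lemma~\ref{lem:gluing}, and this is the heart of the proof. If we wrote down one commutator for each pair of steps, the total would be quadratic in~$d$. Section~\ref{subsec:commutators} contains two elementary lemmas that avoid this, and they are combined in Section~\ref{subsec:two}.

\subsection{Adjoining one generator}\label{subsec:one}

Here we use two known ideas. Steinberg groups of degree at least~4 over finitely presented rings are finitely presented, by Krsti\'c and McCool~\cite{KrsticMcCool}, and one gains uniformity in $b$ by regarding $\SL_{4b}$ as an elementary group over $b\times b$ matrices, as in Kassabov's work~\cite{Kassabov}. We give a direct argument, which yields an explicit number of relators.

\begin{lemma}\label{lem:ring}
Let $\Omega$ be a non-empty finite set and let $z_1,\ldots,z_s$ generate the $\F$-algebra $\F^\Omega$. Then $\F^\Omega$ is defined, as an associative $\F$-algebra on these generators, by $s$ relations.
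\end{lemma}

\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. The subalgebra generated by $z_1,\ldots,z_{s-1}$ consists of the functions that are constant on the parts $\Omega_i$ of some partition of $\Omega$, and by induction it is defined by $s-1$ relations. Let $\varepsilon_i$ be the characteristic function of $\Omega_i$, written as a polynomial in $z_1,\ldots,z_{s-1}$. Since the generators separate points, $z_s$ is injective on each $\Omega_i$. Put $P_i(\zeta)=\prod_{\omega\in\Omega_i}(\zeta-z_s(\omega))$ and adjoin the relation
\[ z_s=\sum_i\varepsilon_i\bigl(z_s+P_i(z_s)\bigr)\varepsilon_i, \]
which holds in $\F^\Omega$. In the algebra so defined the $\varepsilon_i$ are orthogonal idempotents with sum~1. They commute with the right-hand side, hence with $z_s$, and the relation then gives $\varepsilon_iP_i(z_s)=0$. So this algebra is spanned by the elements $\varepsilon_iz_s^{\,j}$ with $0\leq j<|\Omega_i|$. It has dimension at most $|\Omega|$ and maps onto $\F^\Omega$, as required.
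\end{proof}

\begin{lemma}\label{lem:six}
The inclusion $G\to G(V)$ extends to an epimorphism $G\ast\langle t\rangle\to G(V)$, with $\langle t\rangle$ infinite cyclic, whose kernel is the normal closure of six elements.
\end{lemma}

\begin{proof}
Put $R=\F[V]$. We have $|\SL_b(\F)|\geq\frac12(2\cdot 3^{b-1})^b\geq 2^{b^2}=|V|$, so we can choose an element $\theta$ of $\SL_b(R)\cong\SL_b(\F)^{|V|}$ with pairwise distinct components. The $b^2$ entries of $\theta$ then generate~$R$. Map $t$ to the block diagonal matrix $\diag(\theta,1,1,1)$. We impose six relations in three stages, each of which holds in $G(V)$.

\emph{The first four relations.} The subgroup $L=\{\diag(1,g)\mid g\in\SL_{3b}(\F)\}$ of $G$ is generated by two elements~\cite{Steinberg}. Two relations thus make $t$ commute with $L$. As $b$ is even, $G$ contains the group $S_4$ of block permutation matrices, and the stabilizer of the first block lies in $L$. So $t$ has conjugates $t_1=t,t_2,t_3,t_4$ that are permuted by $S_4$ in the natural way, and $t_i$ centralizes the copy of $\SL_{3b}(\F)$ that omits the $i$th block. We also impose
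\[ [t_1,t_2]=1\qquad\text{and}\qquad[t_1t_2,E_{12}(1)]=1, \]
and call the resulting group $\Gamma_1$. In it, $[t_i,t_j]=[t_it_j,E_{ij}(1)]=1$ for all $i\neq j$.

Let $F=\SL_b(\F)\ast\langle\tau\rangle$, with $\langle\tau\rangle$ infinite cyclic. Define $\iota_i\colon F\to\Gamma_1$ by placing $\SL_b(\F)$ in the $i$th diagonal block and sending $\tau$ to $t_i$. The four images commute with each other, so we obtain a homomorphism $F^4\to\Gamma_1$. The element $E_{ij}(1)$ centralizes $\iota_k(F)$ for $k\neq i,j$. It commutes with $\iota_i(f)\iota_j(f)$ for $f=\tau$ and for $f\in\SL_b(\F)$, hence for all $f\in F$. Lemma~\ref{lem:diagonal}, with $D=F^4$ and coefficient ring $\F$, now gives a homomorphism
\[ \psi\colon\St_4(\F[F])\to\Gamma_1,\qquad\psi(x_{ij}(f))=E_{ij}(1)^{\iota_j(f)}\quad(f\in F). \]

\emph{The fifth relation.} Let $\pi\colon\F[F]\to\Mat_b(R)$ be the algebra homomorphism that is the inclusion on $\SL_b(\F)$ and sends $\tau$ to $\theta$. Since $\SL_b(\F)$ spans $\Mat_b(\F)$, it is onto. For every $r\in\F[F]$ the image of $\psi(x_{ij}(r))$ in $G(V)$ is $E_{ij}(\pi(r))$. If $r\in\F[\SL_b(\F)]$, then
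\begin{equation}\label{eq:constant}
\psi(x_{ij}(r))=E_{ij}(\pi(r))
\end{equation}
holds already in $\Gamma_1$, by a calculation in $G$.

Let $J_0$ be the kernel of the restriction of $\pi$ to $\F[\SL_b(\F)]$. We claim that $\ker\pi$ is generated as an ideal by $J_0$ and one further element $r_0$. The algebra $\F[F]/(J_0)$ contains $\Mat_b(\F)$, so it is the algebra of $b\times b$ matrices over the centralizer of $\Mat_b(\F)$. We may therefore speak of the entries of $\tau$. By Lemma~\ref{lem:ring}, the algebra $R$ is defined on the entries of $\theta$ by the vanishing of $b^2$ non-commutative polynomials. Evaluate these at the entries of $\tau$, arrange the results in a $b\times b$ matrix, and let $r_0\in\F[F]$ be a preimage of this matrix. Then $r_0\in\ker\pi$, and there is a homomorphism $\Mat_b(R)\to\F[F]/(J_0,r_0)$ that fixes $\Mat_b(\F)$ and sends $\theta$ to $\tau$. It sends $\theta^{-1}$ to $\tau^{-1}$, so it is onto. As $\Mat_b(R)$ is finite and $\pi$ is onto, the claim follows.

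Let $\Gamma_2$ be obtained from $\Gamma_1$ by imposing $\psi(x_{12}(r_0))=1$. By~\eqref{eq:constant} and the observation after Proposition~\ref{prop:K2}, the map $\psi$ induces a homomorphism from $\St_4(\Mat_b(R))$ to $\Gamma_2$. By Proposition~\ref{prop:K2} its domain is $\mathrm{E}_4(\Mat_b(R))=\SL_{4b}(R)=G(V)$. We have thus obtained $\bar\psi\colon G(V)\to\Gamma_2$. Its composite with $\Gamma_2\to G(V)$ is the identity, and by~\eqref{eq:constant} its image contains $G$.

\emph{The sixth relation.} Finally impose $t=\bar\psi(\diag(\theta,1,1,1))$. This makes $\bar\psi$ surjective, and hence an isomorphism.
\end{proof}

\subsection{Two lemmas on commutators}\label{subsec:commutators}

If a product is trivial and all but one of its factors commute with an element, then so does the remaining factor. This is a classical way of merging two relations into one, see for instance~\cite{CampbellRobertson}. We use it to merge an unbounded number of relations.

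A \emph{face} of the cube $\{0,1\}^m$ is a subset obtained by fixing the values of some (possibly none or all) of the coordinates. There are $3^m$ faces.

\begin{lemma}\label{lem:cube}
Let $x_a$ and $y_a$, for $a\in\{0,1\}^m$, be elements of a group. Suppose that the $x_a$ have odd order and commute with each other, and that the $y_a$ satisfy $y_a^2=1$ and commute with each other. If
\[ \Bigl[\,\prod_{a\in Q}x_a,\ \prod_{a\in Q}y_a\Bigr]=1\qquad\text{for every face }Q, \]
then $[x_a,y_c]=1$ for all $a,c\in\{0,1\}^m$.
\end{lemma}

\begin{proof}
We use induction on the Hamming distance between $a$ and $c$. Let $Q$ be the smallest face containing $a$ and $c$. For $p\in Q$ let $p^*$ be the vertex of $Q$ opposite to $p$, so that $a^*=c$. Two vertices of $Q$ that are not opposite are closer to each other than $a$ and $c$ are. By induction, therefore, the subgroups $L_p=\langle x_p,y_{p^*}\rangle$ for distinct $p\in Q$ centralize each other. The hypothesis for $Q$ becomes
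\[ \prod_{p\in Q}[x_p,y_{p^*}]=1. \]
So $z=[x_a,y_c]$ lies in the product of the $L_p$ with $p\neq a$, and is thus central in $L_a$. It follows that $z^k=[x_a^k,y_c]=[x_a,y_c^k]$ for all $k$. The order of $z$ is then odd and divides~2, whence $z=1$.
\end{proof}

\begin{excursion}
The saving from $4^m$ to $3^m$ is that of Karatsuba's multiplication algorithm~\cite{Karatsuba}, and the pairs $(p,p^*)$ play the part of the induced matchings in~\cite{AlonMoitraSudakov}. Coprimality is essential. For finite abelian groups $A$ and $B$, the kernel $K$ of $A\ast B\to A\times B$ satisfies $K/[K,A\ast B]\cong A\otimes B$. So if $A$ and $B$ are elementary abelian of rank $2^m$ for the same prime, then $4^m$ relators are needed. In a finite nilpotent group the rank is attained at a single prime, whereas $G(U)$ is generated over $G$ both by an abelian group of odd order and by an abelian $2$-group. This is how our groups escape~\eqref{eq:GS}.
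\end{excursion}

The second lemma packs a rectangular array of unrelated commutators into one relation.

\begin{lemma}\label{lem:grid}
Let $\alpha$ and $\beta$ run through two finite ordered sets, and let $X_{\alpha\beta}$, $Y_{\alpha\beta}$, $\sigma_\alpha$, $\tau_\beta$ be elements of a group such that:
\begin{itemize}
\item[\textup{(a)}] every $X_{\alpha\beta}$ and $Y_{\alpha\beta}$ has odd order, and every $\sigma_\alpha$ commutes with every $\tau_\beta$;
\item[\textup{(b)}] $\sigma_\alpha$ inverts the elements $X$ with first index $\alpha$, and commutes with all other $X$ and all $Y$;
\item[\textup{(c)}] $\tau_\beta$ inverts the elements $Y$ with second index $\beta$, and commutes with all other $Y$ and all $X$.
\end{itemize}
Then the relation
\begin{equation}\label{eq:grid}
\prod_\beta\prod_\alpha X_{\alpha\beta}^{\,Y_{\alpha\beta}}=\prod_\beta\prod_\alpha X_{\alpha\beta}
\end{equation}
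implies that $[X_{\alpha\beta},Y_{\alpha\beta}]=1$ for all $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
Fix $\beta$, let $C$ be the centralizer of $\tau_\beta$, and put $W_\alpha=X_{\alpha\beta}^{\,Y_{\alpha\beta}}$. The right-hand side of~\eqref{eq:grid} lies in $C$, and so do all factors on the left whose second index is not $\beta$. Hence $\prod_\alpha W_\alpha\in C$.

We show by induction on $\alpha$ that $W_\alpha\in C$. If this is known for all smaller indices, then $W_\alpha T\in C$, where $T=\prod_{\alpha'>\alpha}W_{\alpha'}$. Conjugating by $\sigma_\alpha\in C$ gives $W_\alpha^{-1}T\in C$. So $W_\alpha^2\in C$, and $W_\alpha\in C$ because $W_\alpha$ has odd order.

Write $X=X_{\alpha\beta}$ and $Y=Y_{\alpha\beta}$. We now have $X^Y=(X^Y)^{\tau_\beta}=X^{Y^{-1}}$. So $X$ commutes with $Y^2$, and hence with $Y$.
\end{proof}

\subsection{Gluing with two relators}\label{subsec:two}

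\begin{lemma}\label{lem:two}
Let $U$ be an elementary abelian $2$-group of rank at most $2^\mu b^2$. Then the kernel of the natural map $G(U)\ast_GG(V)\to G(U\times V)$ is the normal closure of two elements.
\end{lemma}

\begin{proof}
Let $M$ be a $b\times b$ matrix whose entries form a basis of $V$. Put $m=5\mu$, so that $2^mb=2^\mu b^2$. Allowing repetitions, we can list the entries of $M$ as $v_{a,i}$ and a generating set of $U$ as $u_{a,j}$, where $a\in\{0,1\}^m$, $i\in I_2$, and $j\in I_4$. For a face $Q$ of $\{0,1\}^m$ put
\[ r_{Q,i}=\sum_{a\in Q}v_{a,i}\in\F[V]\qquad\text{and}\qquad u_{Q,j}=\prod_{a\in Q}u_{a,j}\in U. \]
Let $\alpha$ run through $I_1\smallsetminus\{1\}$ and $\beta$ through $I_3$. Since $\mu\geq 2$, we have
\[ 3^m=243^\mu\leq 256^\mu-16^\mu=(b-1)b. \]
So we can assign a face $Q=Q(\alpha,\beta)$ to each pair $(\alpha,\beta)$ in such a way that every face occurs. Define
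\[ X_{\alpha\beta}=\prod_{i\in I_2}e_{\alpha i}(r_{Q,i})\in G(V),\qquad Y_{\alpha\beta}=\prod_{j\in I_4}e_{\beta j}(u_{Q,j})\in G(U), \]
and let $\sigma_\alpha=h_{1\alpha}(-1)$ and $\tau_\beta=h_{1\beta}(-1)$, which lie in $G$. Conditions (a)--(c) of Lemma~\ref{lem:grid} hold in the amalgam, since each instance of them is a matrix identity in $G(U)$ or in $G(V)$. Our first relation is~\eqref{eq:grid} for these elements.

For $u\in U$ let $z(u)\in G(U)$ be the scalar matrix with diagonal entries $u$. It has determinant~1 because $n$ is even, and it centralizes $G$. Put $Z=E_{12}(M)\in G(V)$. Our second relation is
\begin{equation}\label{eq:average}
Z^{|U|}=\prod_{u\in U}Z^{z(u)},
\end{equation}
with the factors in any fixed order. Both relations hold in $G(U\times V)$, where $X_{\alpha\beta}$ commutes with $Y_{\alpha\beta}$ and $z(u)$ is central. Let $\Gamma$ be the quotient of the amalgam by these two relations. By Lemma~\ref{lem:gluing} it is enough to show that, in $\Gamma$, the element $e_{12}(v)$ commutes with $h_{34}(u)$ and with $h_{12}(u)$ for every entry $v$ of $M$ and every $u\in U$.

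\emph{Commutation with $h_{34}(u)$.} Fix a face $Q=Q(\alpha,\beta)$ and indices $i\in I_2$ and $j\in I_4$, and choose $\beta'\in I_3\smallsetminus\{\beta\}$. By Lemma~\ref{lem:grid}, the element $X_{\alpha\beta}$ commutes with $Y_{\alpha\beta}$. It also commutes with $e_{j\beta'}(1)$, and therefore with
\[ [Y_{\alpha\beta},e_{j\beta'}(1)]=e_{\beta\beta'}(u_{Q,j}). \]
This last element commutes with $e_{i1}(1)$ as well, and therefore with
\[ [X_{\alpha\beta},e_{i1}(1)]=e_{\alpha1}(r_{Q,i}). \]
By relabelling, $e_{12}(r_{Q,i})$ commutes with $e_{34}(u_{Q,j})$ and $e_{43}(u_{Q,j})$. It commutes with $e_{34}(1)$ and $e_{43}(1)$ too, and for all $u\in U$ we have
\[ h_{34}(u)=e_{34}(u)\,e_{43}(-u)\,e_{34}(u)\;e_{34}(-1)\,e_{43}(1)\,e_{34}(-1). \]
Hence
\[ e_{12}(r_{Q,i})=\prod_{a\in Q}e_{12}(v_{a,i})\qquad\text{commutes with}\qquad h_{34}(u_{Q,j})=\prod_{a\in Q}h_{34}(u_{a,j}). \]
This holds for every face $Q$. For each pair $(i,j)$ we may thus apply Lemma~\ref{lem:cube} to $x_a=e_{12}(v_{a,i})$ and $y_a=h_{34}(u_{a,j})$. It follows that every $e_{12}(v_{a,i})$ commutes with every $h_{34}(u_{c,j})$. After relabelling,
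\begin{equation}\label{eq:cross}
[e_{ij}(v),h_{kl}(u)]=1\quad\text{for all entries $v$ of $M$, all $u\in U$, and all distinct $i,j,k,l$.}
\end{equation}

\emph{Commutation with $h_{12}(u)$.} Let $u\in U$ and write $z(u)=z''z'$, where $z'$ is a product of matrices $h_{kl}(u)$ with $k,l\in I_1\cup I_2$, and $z''$ is such a product with $k,l\in I_3\cup I_4$. By~\eqref{eq:cross}, $z''$ commutes with $Z$ and $z'$ commutes with $E_{43}(M)$. So $Z^{z(u)}=Z^{z'}$ commutes with $E_{43}(M)$. It also commutes with $E_{14}(1)$ and $E_{32}(1)$, because both $Z$ and $z(u)$ do. Since
\[ Z=\bigl[[E_{14}(1),E_{43}(M)],E_{32}(1)\bigr], \]
we conclude that $Z^{z(u)}$ commutes with $Z$. As $z$ is a homomorphism, all the factors on the right-hand side of~\eqref{eq:average} commute with each other. Conjugation by $z(u)$ permutes these factors, so $z(u)$ commutes with $Z^{|U|}$. Now $Z^3=1$ and $|U|$ is a power of~2, whence $z(u)$ commutes with $Z$.

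Let $v$ be the entry of $Z$ in position $(\alpha,i)$, where $\alpha\in I_1$ and $i\in I_2$, and take any $\beta\in I_3$ and $j\in I_4$. Then $[[e_{\beta\alpha}(1),Z],e_{ij}(1)]=e_{\beta j}(v)$. By relabelling, $e_{12}(v)$ lies in $\langle G,Z\rangle$, and so it commutes with $z(u)$. Finally,
\[ h_{12}(u)=z(u)\,h_{34}(u)\,h_{56}(u)\cdots h_{n-1,n}(u), \]
so~\eqref{eq:cross} shows that $e_{12}(v)$ commutes with $h_{12}(u)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{subsec:proofA}

We begin with three standard facts, which hold for every $G=\SL_n(\F)$ with $n\geq 5$. Recall that $G$ is perfect, has rank~2 \cite{Steinberg}, and has only central proper normal subgroups. Let $g\in G$ be non-central.
\begin{itemize}
\item[(i)] We have $N\leq|G|^{\rank(G^N)}$, since the $N$ projections are distinct homomorphisms $G^N\to G$.
\item[(ii)] We have $\rank(G^{N+1})\leq\rank(G^N)+1$. Indeed, embed $G^N$ in $G^{N+1}$ by repeating the last coordinate. The conjugates of $(1,\ldots,1,g)$ under the image generate the last factor, so this element and the image together generate $G^{N+1}$.
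\item[(iii)] If $N\leq N'$, then $G^N$ is the quotient of $G^{N'}$ by the normal closure of one element, namely the element with $N$ coordinates equal to $1$ and the others equal to $g$. This is because $[g,G]=G$.
\end{itemize}

Now let $d\geq 2$, put $\kappa=26d$, and choose $\mu$ with $2^\mu\geq\kappa$. By (i) and (ii) there is an $N$ with $\rank(G^N)=d$. Since $3^{16}<2^{26}$, it satisfies
\[ N\leq|G|^d\leq 3^{16b^2d}<2^{\kappa b^2}=|V^\kappa|. \]

By a theorem of Guralnick, Kantor, Kassabov, and Lubotzky~\cite{GKKL}, every group $\SL_n(q)$ has a finite presentation with at most 25 relators. We start from such a presentation of $G$. Lemma~\ref{lem:six} extends it to a presentation of $G(V)$ at the cost of six relators. Suppose that it has been extended to a presentation of $G(V^k)$, where $1\leq k<\kappa$. By Lemma~\ref{lem:six}, one more generator and six more relators give a presentation of $G(V^k)\ast_GG(V)$. As $V^k$ has rank at most $2^\mu b^2$, Lemma~\ref{lem:two} shows that two further relators give a presentation of $G(V^{k+1})$. So $G(V^\kappa)$ has a presentation with at most $25+6\kappa+2(\kappa-1)$ relators, and by (iii) the group $G^N$ has one with at most $8\kappa+24$ relators.

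It remains to pass to a generating set of $G^N$ of size $d$. Adjoin its elements as new generators, together with $d$ relators expressing them in the old ones. The relations that express the old generators in the new ones are then consequences, and Tietze transformations use them to eliminate the old generators. The resulting presentation of $G^N$ has $d$ generators and at most
\[ 8\kappa+24+d=209d+24\leq 250d \]
relators. \qed

\section{Proving Theorem~\ref{thm:C}}\label{sec:C}

When $n$ is fixed there are too few rows for Lemma~\ref{lem:grid} to help. Instead we use a variant of Lemma~\ref{lem:cube} that needs fewer relations, at the price that they are no longer single commutators.

\begin{lemma}\label{lem:staircase}
Let $x_1,\ldots,x_k$ be commuting elements of odd order in a group, and let $y_1,\ldots,y_k$ be commuting elements with $y_j^2=1$. Suppose that
\[ \prod_{i+2j=s}[x_i,y_j]=1\qquad\text{and}\qquad\prod_{2i+j=s}[x_i,y_j]=1\qquad(3\leq s\leq 3k), \]
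where the factors of each product are taken in any order. Then $[x_i,y_j]=1$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
We use induction on $i+j$. Consider another factor $[x_{i'},y_{j'}]$ of the first product for $s=i+2j$. If $j'>j$, then $i'+j'<i+j$ and the factor is trivial. If $j'<j$, then $x_i$ commutes with $y_{j'}$ by induction, and with $x_{i'}$ by hypothesis. So $x_i$ commutes with all the other factors, and hence with $[x_i,y_j]$. In the same way, the second product for $s=2i+j$ shows that $y_j$ commutes with $[x_i,y_j]$. As in the proof of Lemma~\ref{lem:cube}, this forces $[x_i,y_j]=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $G=\SL_n(q)$. As in (ii) of Section~\ref{subsec:proofA}, the group $G(\Z_2)\cong G\times G$ is generated by $G$ and one more element. So it is obtained from $G$ by adjoining one generator and some finite number $c$ of relators.

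We claim that if $W$ is an elementary abelian $2$-group of rank $K=2^\nu$, then $G(W)$ is obtained from $G$ by adjoining $K$ generators and at most $(c+3\nu)K$ relators. We have just seen this for $\nu=0$. For $\nu\geq 1$ write $W=U\times V$, where $U$ and $V$ have bases $u_1,\ldots,u_k$ and $v_1,\ldots,v_k$ with $k=K/2$. By induction, $G(U)\ast_GG(V)$ is obtained from $G$ by adjoining $K$ generators and at most $(c+3(\nu-1))K$ relators. Impose the relations of Lemma~\ref{lem:staircase} for
\[ x_i=e_{12}(v_i)\qquad\text{and}\qquad y_j=h_{12}(u_j)h_{34}(u_j). \]
There are fewer than $6k=3K$ of them, and they hold in $G(W)$. By Lemmas~\ref{lem:staircase} and~\ref{lem:gluing} the resulting group is $G(W)$, which proves the claim.

Given $N\geq 2$, let $K=2^\nu$ be the least power of~2 with $2^K\geq N$, so that $K\leq 2\log_2N$. Fix a finite presentation of $G$, with $g_0$ generators and $r_0$ relators. By the claim and by (iii) of Section~\ref{subsec:proofA}, the group $G^N$ has a presentation with $g_0+K$ generators and at most $r_0+(c+3\log_2K)K+1$ relators.
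\end{proof}

\begin{thebibliography}{99}

\bibitem{AlonMoitraSudakov}
N.~Alon, A.~Moitra, B.~Sudakov, Nearly complete graphs decomposable into large induced matchings and their applications, J. Eur. Math. Soc. 15 (2013) 1575--1596.

\bibitem{Bridson}
M.~R. Bridson, Concise presentations of direct products, arXiv:1710.05904.

\bibitem{CampbellRobertson}
C.~M. Campbell, E.~F. Robertson, A deficiency zero presentation for $SL(2,p)$, Bull. Lond. Math. Soc. 12 (1980) 17--20.

\bibitem{CunoWilliams}
J.~Cuno, G.~Williams, A class of digraph groups defined by balanced presentations, arXiv:1806.10442.

\bibitem{Ershov}
M.~Ershov, Golod--Shafarevich groups: a survey, Int. J. Algebra Comput. 22 (2012), arXiv:1206.0490.

\bibitem{GolodShafarevich}
E.~S. Golod, I.~R. Shafarevich, On the class field tower, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964) 261--272.

\bibitem{GKKL}
R.~M. Guralnick, W.~M. Kantor, M.~Kassabov, A.~Lubotzky, Presentations of finite simple groups: a computational approach, J. Eur. Math. Soc. 13 (2011) 391--458.

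\bibitem{Hall}
P.~Hall, The Eulerian functions of a group, Q. J. Math. 7 (1936) 134--151.

\bibitem{HNO}
G.~Havas, M.~F. Newman, E.~A. O'Brien, Groups of deficiency zero, in: Geometric and computational perspectives on infinite groups, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 25, American Mathematical Society, Providence, RI, 1996, pp. 53--67.

\bibitem{Karatsuba}
A.~Karatsuba, Yu.~Ofman, Multiplication of many-digital numbers by automatic computers, Dokl. Akad. Nauk SSSR 145 (1962) 293--294.

\bibitem{Kassabov}
M.~Kassabov, Universal lattices and unbounded rank expanders, Invent. Math. 170 (2007) 297--326.

\bibitem{KrsticMcCool}
S.~Krsti\'c, J.~McCool, Presenting $GL_n(k\langle T\rangle)$, J. Pure Appl. Algebra 141 (1999) 175--183.

\bibitem{Mennicke}
J.~Mennicke, Einige endliche Gruppen mit drei Erzeugenden und drei Relationen, Arch. Math. (Basel) 10 (1959) 409--418.

\bibitem{Steinberg}
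R.~Steinberg, Generators for simple groups, Can. J. Math. 14 (1962) 277--283.

\bibitem{SuslinTulenbaev}
A.~A. Suslin, M.~S. Tulenbaev, Stabilization theorem for the Milnor $K_2$-functor, Zap. Nauchn. Sem. LOMI 64 (1976) 131--152; English translation in J. Sov. Math. 17 (1981) 1804--1819.

\bibitem{Weibel}
C.~A. Weibel, The $K$-book: an introduction to algebraic $K$-theory, Grad. Stud. Math. 145, American Mathematical Society, Providence, RI, 2013.

\bibitem{Wiegold}
J.~Wiegold, Growth sequences of finite groups, J. Aust. Math. Soc. 17 (1974) 133--141.

\end{thebibliography}

\end{document}
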